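\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,url}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Mat}{\operatorname{M}}
\newcommand{\SB}{\operatorname{SB}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\ed}{\operatorname{ed}}
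\newcommand{\ind}{\operatorname{ind}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sep}{\mathrm{sep}}
\renewcommand{\phi}{\varphi}


\begin{document}

\title[Canonical dimension of Severi-Brauer varieties]
{Counterexamples to the conjecture of\\
Colliot-Th\'el\`ene, Karpenko and Merkurjev\\
on canonical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Central simple algebras, Severi-Brauer varieties, Weil transfer,
canonical dimension, essential dimension, Clifford algebras,
characters of finite groups, Schur index}
\subjclass[2020]{16K50, 14E05, 11E88, 20C05}

\begin{abstract}
Colliot-Th\'el\`ene, Karpenko and Merkurjev conjectured that the
canonical dimension of a Severi-Brauer variety is the sum of its
canonical $p$-dimensions. We disprove this conjecture in every
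characteristic other than $2$. For every odd $d$ and every sufficiently
large $r$ we construct a division algebra of degree $2^r d$ over
a rational function field whose Severi-Brauer variety has canonical
dimension $2^r-1$. Thus the odd primes contribute nothing.
We deduce that every division algebra of this degree has the same
property over a suitable field extension which preserves its index.
As an application, we obtain absolutely irreducible characters of finite
groups with Schur index $2^r d$ and essential dimension $2^r-1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a central division algebra of degree $n$ over a field $k$,
and let $\SB(A)$ be its Severi-Brauer variety. The canonical dimension
$\cd \SB(A)$ is the smallest transcendence degree of a generic splitting
field of $A$. Write $n_p$ for the largest power of a prime $p$
dividing $n$. By a theorem of Karpenko, the canonical $p$-dimension of
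$\SB(A)$ is $n_p-1$. Together with the primary decomposition of $A$,
this gives
\begin{equation} \label{e.bounds}
\max_p \, (n_p-1) \; \leqslant \; \cd \SB(A) \; \leqslant \;
\sum_p \, (n_p-1) \, .
\end{equation}
Colliot-Th\'el\`ene, Karpenko and Merkurjev~\cite[\S1]{ckm} proposed that
the upper bound is always attained, and proved this for $n=6$ in
characteristic zero. The statement is now known as their conjecture;
see~\cite[Conjecture 3.10]{bdh}. It serves as a hypothesis in computations
of the essential dimension of vector bundles on curves~\cite{bdh}
and of quiver representations~\cite{scavia}, and it was extended
to finite subgroups of the Brauer group in~\cite[Conjecture 47]{loetscher}.

The same problem arises in the representation theory of finite groups.
Karpenko and Reichstein~\cite{kr} identified the essential dimension
$\ed(\chi)$ of a character $\chi$ with the canonical dimension of a product
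of Weil transfers of generalized Severi-Brauer varieties. They computed
$\ed_p(\chi)$ for irreducible $\chi$, and products were treated further
in~\cite{products}. These methods see one prime at a time.
For an absolutely irreducible $k$-valued character, the variety in question
is an ordinary Severi-Brauer variety, and the conjecture predicts that
$\ed(\chi)=\sum_p \ed_p(\chi)$.

In this paper we show that the conjecture is false, and that it can be
the \emph{lower} bound in~\eqref{e.bounds} which is attained.
For every odd integer $d$ and every sufficiently large $r$, we construct
a central division algebra $A$ such that
\[ \deg A = 2^r d \qquad \text{and} \qquad \cd \SB(A) = 2^r-1 \, . \]
The base field can be a field of rational functions over $\bbQ$ or
over $\bbC$; see Corollary~\ref{cor.ckm}. Our main result,
Theorem~\ref{thm.main}, is more general. Let $Z$ be any product of Weil
transfers of generalized Severi-Brauer varieties which has a closed point
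of odd degree. Then, over a purely transcendental extension of the base
field, there is a division algebra $D$ of $2$-power degree such that
$\cd(\SB(D)\times Z)=\dim \SB(D)$.

The idea is to map $\SB(D)$ and $Z$ to the same torus $T$, where
$\dim T=\dim Z$, and to show that the fiber product has a point
over the function field $K$ of $\SB(D)\times Z$.
In Section~\ref{sect.similarity} we show that, if $D$ contains the Clifford
algebra of a quadratic form $q$, then a point in the image of $\SB(D)(K)$
in $T(K)$ can be multiplied by values of $q$ without leaving this image.
In Section~\ref{sect.divisor} we prove a result which supplies many such
values. The values of $q$ behave here like sums of squares in real geometry,
in that the relevant ones survive a small perturbation.
In Section~\ref{sect.valued} we construct a field extension $F/k$ of odd
degree, over which $Z$ is rational, and which has one ``real'' place,
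the others being ``complex''. Over $F$ the two maps to $T$ are easy to match.
In Section~\ref{sect.averaging} we descend to $k$ by forming a weighted
average concentrated at the real place, and we show that the resulting error
is a quotient of two values of $q$. The main theorem is proved in
Section~\ref{sect.main}. In the last section we deduce that \emph{every}
division algebra of degree $2^r d$, with $d>1$ odd and $r$ large, becomes
a counterexample over a suitable field extension
(Corollary~\ref{cor.every}). In particular, the formula
$\ed(\chi)=\sum_p\ed_p(\chi)$ fails (Corollary~\ref{cor.characters}).

\section{Notation and preliminaries}
\label{sect.prel}

All fields are assumed to be of characteristic different from $2$.
If $E$ and $F$ are field extensions of $k$ and $E\otimes_k F$ is a field,
we denote it by $EF$. The Weil transfer is denoted by $R_{L/k}$.
If $\eta$ is a section of a line bundle on a variety $P$, then $P_\eta$
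is the open subset where $\eta\neq0$. We often use the same letter for
an object and for its base change.

\subsection{Canonical dimension}
\label{sect.cd}

Let $X$ be a smooth projective geometrically integral $k$-variety.
Then $\cd X$ is the least integer $c$ with the following property:
every field $K/k$ with $X(K)\neq\emptyset$ has a subfield $K_0/k$ with
$X(K_0)\neq\emptyset$ and $\trdeg_k K_0\leqslant c$. It suffices to test
this property on $K=k(X)$. The number $\cd X$ depends only on the class
of fields over which $X$ has a point, and it does not increase when
the base field is extended. For these facts see~\cite{merkurjev},
especially \S4. We will use Karpenko's theorem in the following form:
\begin{equation} \label{e.karpenko}
\cd\SB(D)=\deg D-1
\end{equation}
if $D$ is a central division algebra of prime power degree;
see~\cite[Theorem 4.3]{upper}.

The next lemma is a weak form of the transfer theorem of
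Roquette and Krashen~\cite{krashen}.

\begin{lem} \label{lem.transfer}
Let $D$ be a central simple $k$-algebra, $L/k$ be a separable field
extension of degree $e$, and $D'$ be a central simple $L$-algebra
Brauer-equivalent to $D_L$. Set $Y:=R_{L/k}\SB(D')$. Then
\[ \cd(\SB(D)\times Z)\leqslant \cd(Y\times Z)+e-1 \]
for every smooth projective geometrically integral $k$-variety $Z$.
\end{lem}

\begin{proof}
Suppose $\SB(D)\times Z$ has a $K$-point. Then so does $Y\times Z$.
Hence $Y\times Z$ has a point over a subfield $K_0\subset K$ with
$\trdeg_k K_0\leqslant\cd(Y\times Z)$. The algebra $D_{K_0}$ is split by
the \'etale algebra $L\otimes_k K_0$, so its index divides $e$.
The Severi-Brauer variety of the underlying division algebra
has dimension at most $e-1$ and has a $K$-point. Now adjoin
the coordinates of this point to $K_0$.
\end{proof}

\subsection{Ideals and idempotents}
\label{sect.idempotents}

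We will consider varieties over a field $k_0$ of the form
\begin{equation} \label{e.Z}
Z=\prod_{i} R_{k_i/k_0}\SB(A_i,m_i) \, .
\end{equation}
Here the product is finite, $k_i/k_0$ is a finite separable field extension,
$A_i$ is a central simple $k_i$-algebra, and $\SB(A_i,m_i)$ is the variety
of right ideals of reduced dimension $m_i$. The varieties $X_\chi$
of~\cite{kr} are of this form. Points of $Z$ are right ideals in the
$k_0$-algebra $\Lambda:=\prod_i A_i$.

Let $Z^*$ be obtained from $Z$ by replacing each $m_i$ with $\deg A_i-m_i$.
The variety $\SB(A_i,m_i)$ has a point over a field exactly when the index
of $A_i$ over this field divides $m_i$; see~\cite[Proposition 3]{blanchet}.
Thus $Z$ and $Z^*$ have points over the same fields.

Let $W$ be the variety of idempotents $\eps$ in $\Lambda$ such that
the ideal $[\eps]:=\eps\Lambda$ lies in $Z$. Geometrically, $W$ is a product
of conjugacy classes of idempotent matrices. In particular, it is a closed
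geometrically integral subvariety of the affine space $\Lambda$.
The map $\eps\mapsto(\eps\Lambda,(1-\eps)\Lambda)$ identifies $W$ with
the open subset of $Z\times Z^*$ formed by pairs of complementary ideals.

\begin{lem} \label{lem.affine}
For every field $K/k_0$, the fiber of $W\to Z^*$ over a $K$-point is an
affine linear subspace of $\Lambda_K$. It projects isomorphically onto
a dense open subset of $Z_K$. In particular, $Z_K$ is rational whenever
$Z(K)\neq\emptyset$.
\end{lem}

\begin{proof}
The fiber over an ideal $J$ is given by the conditions $\eps J=0$ and
$1-\eps\in J$, which are affine linear in $\eps$. Its image in $Z_K$
is the variety of complements to $J$. Geometrically, this is a product
of open Schubert cells.
\end{proof}

\section{Severi-Brauer varieties and similarity factors}
\label{sect.similarity}

Let $L/k$ be a separable field extension of degree $e$, let $H$ be
a quaternion algebra over $L$, and let $E\subset H$ be a quadratic field
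extension of $L$. Write $H=E\oplus \mathbf{j}E$, where $\mathbf{j}$ is
an invertible pure quaternion such that $\mathbf{j}\xi=\bar\xi\mathbf{j}$
for $\xi\in E$, and define $\pi\colon H\to E$ by
$\pi(\xi_1+\mathbf{j}\xi_2):=\xi_2$. Let $H^0$ be the space of pure
quaternions. We introduce the $k$-varieties
\[ V:=R_{L/k}\bbP(H^0), \qquad G:=R_{L/k}\GL_1(H), \qquad
T:=R_{E/k}\Gm/R_{L/k}\Gm \, . \]
The torus $T$ is open in $R_{L/k}\bbP(E)\simeq R_{L/k}\bbP^1$, so it is
rational of dimension $e$. The group $G$ acts on $V$ on the right by
$v\cdot g:=\bar g v g$, and $\pi$ induces a rational map
$\pi\colon V\dasharrow T$.

\begin{lem} \label{lem.orbits}
Over an algebraic closure of $k$, the map $\pi$ restricts to a dominant
rational map from every $G$-orbit in $V$ to $T$.
\end{lem}

\begin{proof}
The orbits of $\GL_2$ in the plane $\bbP(H^0)$ are a smooth conic and its
complement. A linear projection $\bbP^2\dasharrow\bbP^1$ is dominant on both.
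The orbits of $G$ are products of $e$ such orbits.
\end{proof}

Now let $C$ be a central simple $L$-algebra of even degree with an orthogonal
involution $\sigma$. Assume that we are given a quadratic space $(C_1,q)$,
where $C_1$ is an $L$-subspace of $C$, such that
\begin{equation} \label{e.clifford}
\sigma(c)=c \quad\text{and}\quad c^2=q(c) \qquad \text{for every } c\in C_1.
\end{equation}
Set $Y:=R_{L/k}\SB(C\otimes_L H^{\op})$.

Suppose a field $L'/L$ splits $C\otimes H^{\op}$, and let $M$ be a simple
module over $(C\otimes H^{\op})_{L'}$. Then $M$ is a right $H_{L'}$-module,
$C_{L'}=\End_{H_{L'}}(M)$, and $\SB(C\otimes H^{\op})_{L'}=\bbP(M)$.
By~\cite[Theorem 4.2]{kmrt}, $\sigma$ is adjoint to a non-singular
skew-hermitian form $h\colon M\times M\to H_{L'}$, which is unique up to
a scalar. Our convention is that $h(xg,x'g')=\bar g\,h(x,x')\,g'$.
The rational map
\[ \bbP(M)\dasharrow\bbP(H^0)_{L'}, \qquad x\mapsto h(x,x), \]
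does not depend on the choice of $(M,h)$. Hence it descends to $L$, and so
does the open subset where $\pi(h(x,x))$ is invertible. Applying $R_{L/k}$,
we obtain an open subset $Y^\circ\subset Y$ and morphisms
\[ \mu\colon Y^\circ\to V \qquad\text{and}\qquad
\phi:=\pi\circ\mu\colon Y^\circ\to T \, . \]

\begin{lem} \label{lem.fibers}
The morphism $\mu$ is dominant, and every fiber of $\phi$ has dimension
at most $\dim Y-e$.
\end{lem}

\begin{proof}
Over an algebraically closed field, Morita equivalence identifies $M$ with
the space of pairs of vectors in a non-degenerate quadratic space of
dimension $\deg C\geqslant2$, and $h(x,x)$ with the Gram matrix of the pair $x$.
Every non-degenerate binary form occurs in this way, so $\mu$ is dominant.
Geometrically, $\phi$ is thus a product of $e$ non-constant maps from
irreducible varieties to curves. This gives the second assertion.
\end{proof}

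The following proposition is our source of rational points on the fibers
of $\phi$. It combines the Hurwitz-Radon construction of similarities
from Clifford modules (see~\cite{shapiro}) with norm principles.

\begin{prop} \label{prop.lift}
Let $F/k$ be a separable field extension of odd degree, and $K/k$ be a field
extension such that $E\otimes_kF\otimes_kK$ is a field.
Let $y\in Y^\circ(K)$ and $g\in G(F)$. Suppose that

\smallskip
(i) $\pi$ is defined at $\mu(y)\cdot g$, and $\beta\in(EFK)^*$ represents
the point $\pi(\mu(y)\cdot g)$ of $T(FK)$,

\smallskip
(ii) $\lambda\in(EFK)^*$ is a quotient of two non-zero values of $q$
over $EFK$.

\smallskip
\noindent
Then the class of $\Nm_{EFK/EK}(\lambda\beta)$ in $T(K)$ lies in
$\phi(Y^\circ(K))$.
\end{prop}

\begin{proof}
The field $L':=LK$ splits $C\otimes H^{\op}$. Choose $(M,h)$ as above,
and view $M$ as a vector space over $EK\subset H_{L'}$. We have
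$\pi(\bar\xi u\xi')=\xi\xi'\pi(u)$ and $\pi(-\bar u)=\pi(u)$
for $u\in H$ and $\xi,\xi'\in E$. Hence $\pi\circ h$ is a symmetric
$EK$-bilinear form on $M$. It is non-degenerate, because
$\pi(u)=\pi(u\mathbf{j})=0$ implies $u=0$. Set $Q(x):=\pi(h(x,x))$.
By the definition of $\phi$, the set $\phi(Y^\circ(K))$ consists of
the classes of the non-zero values of $Q$.

Write $\Nm:=\Nm_{EFK/EK}$, and let $x\in M$ represent $y$.
Multiplying $\beta$ by an element of $(LFK)^*$ does not change the class of
$\Nm(\beta)$ in $T(K)$. So we may assume that $\beta=Q(xg)$.
Now $u\mapsto Q(xu)$ is a binary quadratic form on the right $EK$-vector
space $H_{L'}$, and it represents $Q(x)\neq0$. It is therefore isometric to
$Q(x)\cdot\Nm_{S/EK}$ for some commutative $EK$-algebra $S$ of dimension $2$.
Thus $\beta$ is $Q(x)$ times the norm of an element of $S\otimes_kF$.
By transitivity of the norm,
\[ \Nm(\beta)\in Q(x)^{[F:k]}\cdot \Nm_{S/EK}(S)=Q(x)\cdot\Nm_{S/EK}(S) \, , \]
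where the equality holds because $[F:k]$ is odd. We conclude that
$\Nm(\beta)$ is a value of $Q$.

The algebra $C\otimes_L EFK$ acts linearly on the $EFK$-vector space
$M\otimes_kF$. By~\eqref{e.clifford}, every $c\in C_1\otimes_LEFK$ is
self-adjoint with respect to $\pi\circ h$ and has square $q(c)$.
Hence $Q(cx')=q(c)Q(x')$ for all $x'$. It follows that $\lambda$ is
a similarity factor of $Q$ over $EFK$. Scharlau's norm
principle~\cite[VII.4.3]{lam} states that the norm of a similarity factor
over a finite extension is a similarity factor over the base field.
So $\Nm(\lambda)$ is a similarity factor of $Q$, and
$\Nm(\lambda)\Nm(\beta)$ is a value of $Q$.
\end{proof}

\section{Quadratic forms along a divisor}
\label{sect.divisor}

In this section $P$ is a geometrically integral projective variety of
dimension $t\geqslant1$ over a field $\Omega$, and $\cM$ is an ample line
bundle on $P$.

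\begin{defn}
A tuple of global sections $c=(c_1,\dots,c_n)$ of a line bundle $\cL$ on $P$
is called \emph{generating} if
\[ c_1H^0(P,\cL)+\dots+c_nH^0(P,\cL)=H^0(P,\cL^2) \, . \]
\end{defn}

If $q$ is a non-degenerate quadratic form in $n$ variables, this says
precisely that the map $q\colon H^0(P,\cL)^n\to H^0(P,\cL^2)$ has surjective
differential at $c$. We want generating tuples $c$ such that $q(c)$ vanishes
along a prescribed divisor. It is essential that $n$ should depend only on
$t$, since the divisor will later be chosen after $q$. In the absence of
the divisor, a bound of this kind underlies the theorem of Fr\"oberg,
Ottaviani and Shapiro~\cite{fos} that a general form of even degree
is a sum of boundedly many squares.

Let $\Omega'/\Omega$ be a finite Galois extension with group $\Gamma$.
Let $\Omega''$ be an intermediate field which is fixed pointwise by every
subgroup of $\Gamma$ of order at most $t$. Let $I'$ be a finite set with
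a \emph{free} action of $\Gamma$, and let
$\delta_j\in H^0(P_{\Omega'},\cM)$, for $j\in I'$, be non-zero sections
such that $\gamma(\delta_j)=\delta_{\gamma j}$ for $\gamma\in\Gamma$.
We assume that
\begin{equation} \label{e.position}
\text{no $t+1$ of the sections $\delta_j$ have a common zero.}
\end{equation}
The product $\Delta:=\prod_{j\in I'}\delta_j$ is defined over $\Omega$.

\begin{lem} \label{lem.gluing}
Let $\psi$ be a non-degenerate ternary quadratic form over $\Omega$ which is
isotropic over $\Omega''$. Let $\cO$ be the semilocal ring of $P$ at
finitely many closed points, and let $m\geqslant1$. Then there is
a unimodular vector $v\in\cO^3$ such that $\psi(v)$ is divisible by
a local equation of $\Delta^m$.
\end{lem}

\begin{proof}
By a \emph{zero} over a ring we mean a unimodular vector on which $\psi$
vanishes. Let $S$ be a semilocal $\Omega$-algebra and $\mathfrak{c}\subset S$
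be an ideal. Units and unimodular vectors lift from $S/\mathfrak{c}$ to $S$.
Moreover, zeros lift from $S/\mathfrak{c}$ to $S$ in each of the following
cases:

\smallskip
(i) $\mathfrak{c}$ is nilpotent,

\smallskip
(ii) $S$ is an $\Omega''$-algebra.

\smallskip
\noindent
In case (i) this holds because the punctured cone $\psi=0$ is smooth.
In case (ii), $\psi$ is similar to the form $X_1X_3-X_2^2$. Its zeros
over a semilocal ring are the vectors $u\cdot(u_1^2,u_1u_2,u_2^2)$, with
$u$ a unit and $(u_1,u_2)$ unimodular, and these data lift.

For $i\geqslant1$, let $S_i$ be the reduced quotient of $\cO$ such that
$\Spec(S_i\otimes\Omega')$ is the set of points of $\Spec(\cO\otimes\Omega')$
where at least $i$ of the $\delta_j$ vanish. We claim that there is a zero
over $S_i$ for every $i$, and we argue by descending induction.
By~\eqref{e.position}, $S_{t+1}$ is the zero ring, so we may assume that
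$i\leqslant t$.

For an $i$-element subset $J\subset I'$, let $\cO_J$ be the reduced quotient
of $\cO\otimes\Omega'$ defined by the vanishing of $\delta_j$ for all $j\in J$.
Set
\[ \widetilde{S}_i:=\Bigl(\prod_{|J|=i}\cO_J\Bigr)^{\Gamma} . \]
The natural map $S_i\to\widetilde{S}_i$ is finite and injective, and it is
an isomorphism away from $\Spec S_{i+1}$. Indeed, all three statements can be
checked over $\Omega'$, where they are clear. The stabilizer
$\Gamma_J\subset\Gamma$ of $J$ acts freely on $J$, so $|\Gamma_J|\leqslant t$.
Since $\widetilde{S}_i$ is a product of rings of the form $\cO_J^{\Gamma_J}$,
it has the structure of an $\Omega''$-algebra.

Let $\mathfrak{c}\subset S_i$ be the conductor, i.e., the annihilator of
$\widetilde{S}_i/S_i$. It is an ideal in both rings, and
$(S_i/\mathfrak{c})_{\mathrm{red}}$ is a quotient of $S_{i+1}$.
By the induction hypothesis and (i), there is a zero over $S_i/\mathfrak{c}$.
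By (ii), its image over $\widetilde{S}_i/\mathfrak{c}$ lifts to a zero $v$
over $\widetilde{S}_i$. The coordinates of $v$ lie in $S_i+\mathfrak{c}=S_i$.
They generate the unit ideal of $S_i$, because
$\Spec\widetilde{S}_i\to\Spec S_i$ is surjective. This proves the claim.

Finally, by (i), a zero over $S_1$ lifts to a zero over $\cO/(\Delta^m)$.
Any unimodular lift of the latter to $\cO^3$ has the desired property.
\end{proof}

\begin{prop} \label{prop.generating}
Let $w:=\binom{2t+2}{t}$, and let $q'$ be an orthogonal sum of $w$
non-degenerate ternary forms over $\Omega$, each of which is isotropic
over $\Omega''$. Then for every $m\geqslant1$ there exist a positive power
$\cL$ of $\cM$ and a generating tuple $c\in H^0(P,\cL)^{3w}$ such that
$q'(c)$ is divisible by $\Delta^m$.
\end{prop}

\begin{proof}
Call an affine open subset of $P$ \emph{good} if, over its coordinate ring,
each of the $w$ ternary forms takes a value divisible by $\Delta^m$ on some
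unimodular vector. By Lemma~\ref{lem.gluing}, every finite set of closed
points lies in a good open subset of the form $P_\eta$, where $\eta$ is
a section of a positive power of $\cM$. Choose such sections
$\eta_0,\dots,\eta_t$ one after another, so that $P_{\eta_i}$ meets every
irreducible component of the complement of
$P_{\eta_0}\cup\dots\cup P_{\eta_{i-1}}$. The dimension of this complement
drops at each step, so $\eta_0,\dots,\eta_t$ have no common zero.
Replacing them by powers, we may assume that they are sections of the same
power $\cN$ of $\cM$. They define a finite morphism $P\to\bbP^t$.
Hence the graded ring $S:=\bigoplus_{i\geqslant0}H^0(P,\cN^i)$ is generated,
as a module over $\Omega[\eta_0,\dots,\eta_t]$, by elements of degree
at most $n_1$, for some $n_1$.

There are exactly $w$ monomials $\omega$ of degree $t+2$ in
$\eta_0,\dots,\eta_t$. We use them to label the ternary summands
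$\psi_\omega$ of $q'$. Each $P_\omega$ is good. So there are vectors
$v_\omega$ and $v_\omega^*$ of regular functions on $P_\omega$ such that
$\psi_\omega(v_\omega)$ is divisible by $\Delta^m$ and the dot product
$v_\omega\cdot v_\omega^*$ is $1$. Choose $n_0$ so that every
$\omega^{n_0}v_\omega^*$ extends to a triple of global sections.
For $n$ sufficiently large,
\[ c_\omega:=\omega^nv_\omega \]
is a triple of global sections of $\cL:=\cN^{(t+2)n}$, and
$\psi_\omega(c_\omega)$ is divisible by $\Delta^m$ on all of $P$.
Set $c:=(c_\omega)_\omega$. Then $q'(c)$ is divisible by $\Delta^m$.

It remains to show that $c$ is generating for large $n$. The ideal of $S$
generated by the coordinates of $c$ contains
$c_\omega\cdot\omega^{n_0}v_\omega^*=\omega^{n+n_0}$ for every $\omega$.
A monomial $\prod\eta_i^{d_i}$ of degree at least $(2t+3)(n+n_0)$ satisfies
\[ \sum_{i=0}^t\Bigl\lfloor\frac{d_i}{n+n_0}\Bigr\rfloor
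\geqslant(2t+3)-(t+1)=t+2 \, , \]
so it is divisible by some $\omega^{n+n_0}$. On the other hand,
$H^0(P,\cL^2)$ is spanned by multiples of monomials of degree at least
$(2t+4)n-n_1$. For large $n$ this number exceeds $(2t+3)(n+n_0)$.
Hence our ideal contains $H^0(P,\cL^2)$, as required.
\end{proof}

\section{An auxiliary valued field}
\label{sect.valued}

Fix a field $k_0$ with separable closure $k_0^{\sep}$.
From now on $\Omega$ will denote the complete discretely valued field
\[ \Omega:=\kappa((\varpi)), \qquad\text{where}\qquad
\kappa:=k_0^{\sep}(x_1,x_2,x_3,\dots) \]
and the $x_i$ are independent variables. Finite-dimensional $\Omega$-vector
spaces will be given the valuation topology.

We will work over a subfield $k\subset\Omega$ which is a finitely generated
purely transcendental extension of $k_0$. To \emph{enlarge} $k$ means to
replace it by a finitely generated purely transcendental extension of $k$
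inside $\Omega$, and to replace every object defined over $k$ by its base
change. Finite field extensions of $k$ remain fields under this operation,
and base changes to $\Omega$ are unaffected. We will enlarge $k$ finitely
many times.

\begin{lem} \label{lem.approx}
Let $N$ be a finite-dimensional $k$-vector space and
$\cU\subset N\otimes_k\Omega$ be a non-empty open subset.
After enlarging $k$, we may assume that $\cU$ contains an element of $N$.
\end{lem}

\begin{proof}
We approximate the coordinates of a point of $\cU$ one at a time.
Given $\xi\in\Omega$, choose $x_i$ transcendental over $k(\xi,\varpi)$.
Then the elements $\xi+\varpi^nx_i$ are transcendental over $k$ and converge
to $\xi$.
\end{proof}

We will say that elements of $\Omega^*$ are \emph{independent} if, modulo
squares in $\Omega^*$, they are equal to pairwise distinct variables $x_i$.

\begin{lem} \label{lem.division}
Let $D$ be a $k$-algebra of dimension $2^n$ generated by $n$ elements, any two
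of which commute or anticommute, and whose squares are independent elements
of $k^*$. Then $D_\Omega$ is a division algebra.
\end{lem}

\begin{proof}
Rescale the generators of $D_\Omega$ so that their squares become distinct
variables. They then generate a $\kappa$-algebra $D_1$ with
$D_\Omega=D_1((\varpi))$. This algebra $D_1$ is a central localization of
a ring of polynomials in commuting or anticommuting variables.
Thus $D_1$ is a finite-dimensional domain, and so is $D_\Omega$.
\end{proof}

The next lemma is the only place where points of odd degree are used.

\begin{lem} \label{lem.F}
Let $Z$ be a $k_0$-variety of the form~\eqref{e.Z} which has a closed point of
odd degree. Let $\Omega'/\Omega$ be a Galois extension whose group $\Gamma$
is a non-trivial finite $2$-group. After enlarging $k$, there exists a finite
separable field extension $F/k$ such that $Z(F)\neq\emptyset$ and
\begin{equation} \label{e.places}
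F\otimes_k\Omega\simeq\Omega\times\Omega'\times\dots\times\Omega' \, .
\end{equation}
In particular, $[F:k]$ is odd.
\end{lem}

\begin{proof}
The hypothesis on $Z$ implies that $\SB(A_i,m_i)$ has a point over
an odd degree extension of $k_i$. Hence the $2$-primary part of $\ind A_i$
divides $m_i$. Let $B_i$ be a central simple $k_i$-algebra representing
the odd part of the Brauer class of $A_i$. Passing to a matrix algebra, we may
assume that its degree $n_i$ is congruent to $1$ modulo $|\Gamma|$.

The algebra $B_i\otimes_{k_0}\Omega$ is a product of copies of
$\Mat_{n_i}(\Omega)$. Consider the matrices in $\Mat_{n_i}(\Omega)$ which
generate an $n_i$-dimensional subalgebra of the form
$\Omega\times\Omega'\times\dots\times\Omega'$. Such matrices exist, and
they form an open set by Krasner's lemma. By Lemma~\ref{lem.approx},
we may assume that there is an element of $B_i\otimes_{k_0}k$ all of whose
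components are of this kind. It generates a maximal \'etale subalgebra
$F_i$ over the field $k_i':=k_i\otimes_{k_0}k$. Since $F_i$ splits $B_i$,
the variety $\SB(A_i,m_i)$ has an $F_i$-point. We thus obtain a morphism
from the finite \'etale $k$-scheme
\[ \mathcal{F}:=\prod_iR_{k_i'/k}\Spec F_i \]
to $Z_k$. The scheme $\mathcal{F}_\Omega$ corresponds to a product of
$\Gamma$-sets, each consisting of one fixed point and some free orbits.
The product again consists of one fixed point and some free orbits.
Take $\Spec F$ to be the connected component of $\mathcal{F}$ which contains
the image of the fixed point.
\end{proof}

\section{Averaging over an extension of odd degree}
\label{sect.averaging}

Throughout this section $Z$ is a $k_0$-variety of the form~\eqref{e.Z}.
We assume that $Z$ has a closed point of odd degree and that its dimension
$e=2^\nu$ is a power of $2$. Set $t:=3e$ and $w:=\binom{2t+2}{t}$.
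Choose pairwise distinct variables
\begin{equation} \label{e.variables}
a,\ b,\ a_1,\ b_1,\ \dots,\ a_\nu,\ b_\nu,\ \alpha_1,\ \dots,\ \alpha_{6w}
\end{equation}
among the $x_i$. To begin with, let $k$ be the field they generate over $k_0$.
Set
\[ L:=k(\sqrt{a_1},\dots,\sqrt{a_\nu}), \qquad H:=(a,b)_L, \qquad
E:=L(\sqrt{a})\subset H \, . \]
Then $[L:k]=e$, and $E_\Omega:=E\otimes_k\Omega$ is a field.
Let $V$, $G$, $T$ and $\pi$ be as in Section~\ref{sect.similarity}, and let
\[ P:=V\times Z^* . \]
This variety has dimension $t$, and $G$ acts on it through the first factor.

Choose $n$ with $2^n>t$, and let $\Omega'$ be obtained from $\Omega$ by
adjoining $2^n$th roots of $\alpha_1,\dots,\alpha_{6w}$. This is a Galois
extension with group $\Gamma\simeq(\bbZ/2^n\bbZ)^{6w}$. A subgroup of order at
most $t$ is contained in $2\Gamma$, so it fixes the field
\[ \Omega'':=\Omega(\sqrt{\alpha_1},\dots,\sqrt{\alpha_{6w}}) \, . \]
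Enlarge $k$ and choose $F/k$ as in Lemma~\ref{lem.F}. Let $I$ be the set of
$k$-embeddings $F\to\Omega'$. By~\eqref{e.places}, $I$ has $[F:k]$ elements.
One of them, which we denote by $0$, takes values in $\Omega$, and $\Gamma$
acts freely on $I':=I\setminus\{0\}$. A subscript $j\in I$ will denote base
change along the embedding $j$. Note that $E\otimes_kF$ embeds in $E_\Omega$,
so it is a field.

Our first step is to match $\pi$ with a map from $Z$ over the field $F$.

\begin{lem} \label{lem.position}
There exist an ample line bundle $\cM$ on $P$, a non-zero section
$\delta\in H^0(P_F,\cM)$, an element $g\in G(F)$, a dense open subset
$Z^\circ\subset Z_F$, and morphisms of $F$-varieties
\[ f\colon Z^\circ\to(R_{E/k}\Gm)_F \qquad\text{and}\qquad
\eps\colon(P_F)_\delta\to W_F \]
with the following properties.

\smallskip
(a) $\eps$ commutes with the projections to $Z^*$, and $[\eps]$ is a dominant
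morphism to $Z^\circ$.

\smallskip
(b) The class of $f([\eps(v,z^*)])$ in $T$ is $\pi(v\cdot g)$.

\smallskip
(c) No $t+1$ of the conjugates $\delta_j$, $j\in I$, have a common zero.
\end{lem}

\begin{proof}
By Lemma~\ref{lem.affine}, $Z_F$ and $T_F$ are rational varieties of the same
dimension. Choose an isomorphism $\iota\colon Z^\circ\to T^\circ$ between dense
open subsets. By Hilbert's Theorem 90, after shrinking them we can lift
$\iota$ to a morphism $f\colon Z^\circ\to(R_{E/k}\Gm)_F$.

Let $U\subset P_F$ be the open set of pairs $(v,z^*)$ such that $\pi(v)$ is
defined and lies in $T^\circ$, and the ideals $\iota^{-1}(\pi(v))$ and $z^*$
are complementary. This pair of ideals defines a morphism
$\eps'\colon U\to W_F$. By Lemmas~\ref{lem.affine} and~\ref{lem.orbits},
$U$ meets every geometric $G$-orbit in $P$.

Geometrically, $P$ is a product of Grassmannians. So its anticanonical bundle
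is ample, as well as $G$-equivariant. Let $\cM$ be a power of this bundle,
so large that the space $N$ of sections over $F$ vanishing on $P_F\setminus U$
has no base points in $U$. Given $(g,\delta')\in G_F\times N$, set
\[ \delta(p):=\delta'(p\cdot g) \qquad\text{and}\qquad
\eps(p):=\eps'(p\cdot g) \, . \]
Then (a) and (b) hold whenever $\delta'\neq0$.

Property (c) is obtained by the usual general translate argument.
For each geometric point $p$ of $P$, the condition $\delta(p)=0$ defines
a proper closed subset of $G_F\times N$. The variety
$S:=R_{F/k}(G_F\times N)$ is open in an affine space, and its geometric points
are families $(g_j,\delta_j')_{j\in I}$. If $J\subset I$ has $t+1$ elements,
the subset of $P\times S$ where $\delta_j(p)=0$ for all $j\in J$ has dimension
at most $t+\dim S-(t+1)$. It therefore does not dominate $S$.
Since $k$ is infinite, a general $k$-point of $S$ satisfies (c).
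\end{proof}

We fix these data and view $\eps$ as a point of $W$ over the function field
$F(P)$. The next proposition, which is the heart of the paper, replaces
$[\eps]$ by a point defined over $k(P)$.

\begin{prop} \label{prop.key}
After enlarging $k$, there exist a point $z\in Z(k(P))$ and a diagonal
quadratic form $q$ over $k$ of even dimension such that

\smallskip
(a) the entries of $q$, together with $a,b,a_1,b_1,\dots,a_\nu,b_\nu$,
are independent,

\smallskip
(b) over $F(P)$ the point $z$ lies in $Z^\circ$, and the element
\[ \lambda:=f(z)/f([\eps])\in EF(P)^* \]
is a quotient of two non-zero values of $q$ over $EF(P)$.
\end{prop}

\begin{proof}
Set
\[ q':=\langle\alpha_1,\dots,\alpha_{3w}\rangle \qquad\text{and}\qquad
q'':=\langle\alpha_1,\dots,\alpha_{6w}\rangle \, . \]
If $F=k$, we can take $z=[\eps]$ and $q=q''$. So assume that
$I'\neq\emptyset$, and let $\Delta:=\prod_{j\in I'}\delta_j$.

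\smallskip
\emph{Step 1: the weighted average.}
Let $m$ be a positive integer, to be chosen in Step 2. For
$\theta\in F\otimes_k\Omega$, set
\[ \eps_\theta:=
\frac{\sum_{j\in I}\theta_j\,\delta_j^{-m}\,\eps_j}
{\sum_{j\in I}\theta_j\,\delta_j^{-m}}
\; \in \; \Lambda\otimes_{k_0}\Omega(P) \, , \]
provided that the denominator is non-zero. The idempotents $\eps_j$ all lie
over the same point of $Z^*$, by Lemma~\ref{lem.position}(a).
Since $\eps_\theta$ is an affine combination of them,
Lemma~\ref{lem.affine} shows that $\eps_\theta$ is a point of $W$.
If $\theta\in F$, both sums are traces from $F$ to $k$, so this point
is defined over $k(P)$.

Let $\theta^0$ be the element $(1,0,\dots,0)$ of~\eqref{e.places}.
Then $\eps_{\theta^0}=\eps_0$. Since $[\eps_0]$ is dominant,
it lies in $Z^\circ_j$ for every $j\in I$. The conditions that $\eps_\theta$ be
defined and that $[\eps_\theta]$ lie in every $Z_j^\circ$ are Zariski open in
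$\theta$. Hence they hold for all $\theta$ sufficiently close to $\theta^0$.
We will only consider such $\theta$.

\smallskip
\emph{Step 2: the error at the place $0$.}
Let $\cO\subset\cO'$ be the coordinate rings of the affine open subsets
$\{\Delta\neq0\}$ and $\{\delta_0\Delta\neq0\}$ of $P_{E_\Omega}$.
We claim that, if $m$ is sufficiently large, then
\begin{equation} \label{e.error}
\frac{f_0([\eps_\theta])}{f_0([\eps_0])}=
\frac{\Phi_1(\theta)}{\Phi_2(\theta)} \, ,
\end{equation}
where $\Phi_1(\theta)$ and $\Phi_2(\theta)$ lie in a fixed finite-dimensional
subspace of $\cO$ and tend to $1$ as $\theta\to\theta^0$. The point of the
claim is that there are no poles along $\delta_0=0$.

Let $W^\circ\subset W_{E_\Omega}$ be the preimage of $Z^\circ_0$, and view
$f_0$ as an invertible function on $W^\circ$. Write $W^\circ$ as a finite
union of principal open subsets $\{u_i\neq0\}$ of the affine variety
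$W_{E_\Omega}$. Replacing the $u_i$ by powers, we may assume that each $f_0u_i$
is regular on $W_{E_\Omega}$. Since $\eps_0$ maps $\Spec\cO'$ into $W^\circ$,
there are $o_i\in\cO'$ such that $\sum o_iu_i(\eps_0)=1$. Set
\[ p_1:=f_0(\eps_0)^{-1}\sum_io_i\,(f_0u_i) \qquad\text{and}\qquad
p_2:=\sum_io_iu_i \, . \]
Extend $p_1$ and $p_2$ to polynomials on $\Lambda$ with coefficients in $\cO'$,
of degree at most $d$, say. Then $p_1(\eps_0)=p_2(\eps_0)=1$. The left hand
side of~\eqref{e.error} equals $p_1(\eps_\theta)/p_2(\eps_\theta)$ whenever
$p_2(\eps_\theta)\neq0$. Now
\[ \eps_\theta=\eps_0+
\frac{\sum_{j\in I'}r_j(\eps_j-\eps_0)}{1+\sum_{j\in I'}r_j}\, ,
\qquad\text{where}\qquad
r_j:=\frac{\theta_j}{\theta_0}\Bigl(\frac{\delta_0}{\delta_j}\Bigr)^m . \]
Consequently, for $i=1,2$,
\[ \Phi_i(\theta):=\Bigl(1+\sum_{j\in I'}r_j\Bigr)^d\,p_i(\eps_\theta) \]
is a polynomial in the $r_j$ with constant term $1$. Its coefficients lie in
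$\cO'\otimes_\Omega\Omega'$ and depend neither on $m$ nor on $\theta$.
For each $j\in I'$, the ring $\cO'\otimes\Omega'$ is obtained from
$\cO\otimes\Omega'$ by inverting $\delta_0/\delta_j$. So we can choose $m$ such
that each of these finitely many coefficients, multiplied by any
$(\delta_0/\delta_j)^m$, lies in $\cO\otimes\Omega'$. Then $\Phi_i(\theta)$ is
a polynomial in the $\theta_j/\theta_0$, $j\in I'$, with constant term $1$ and
with coefficients in $\cO\otimes\Omega'$. Being $\Gamma$-invariant,
$\Phi_i(\theta)$ lies in $\cO$. This proves the claim.

\smallskip
\emph{Step 3: representation over $\Omega$.}
Choose $m'$ so that $\Delta^{m'}\Phi_i(\theta)$ is regular on $P_{E_\Omega}$
for $i=1,2$ and all $\theta$. Since $\sqrt{-1}\in\Omega$, the form $q'$ is
a sum of $w$ ternary forms which are isotropic over $\Omega''$.
In view of Lemma~\ref{lem.position}(c), Proposition~\ref{prop.generating}
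applies. It gives a power $\cL$ of $\cM$ and a generating tuple
$c\in H^0(P_\Omega,\cL)^{3w}$ such that $\Delta^{m'}$ divides $q'(c)$.
We have $q'(c)\neq0$, because $q'$ is anisotropic over $\Omega$ and $P_\Omega$
is rational.

Consider the $k$-vector spaces $N_1:=H^0(P,\cL)$ and $N_2:=H^0(P,\cL^2)$.
For every commutative $k$-algebra $S$, the form $q''$ defines a map
\[ q''_S\colon(N_1\otimes_kS)^{6w}\to N_2\otimes_kS \, . \]
Let $\cU$ be the set of non-zero interior points of the image of
$q''_{E_\Omega}$. The differential of this map at $(c,0)$ is surjective.
By the implicit function theorem over the complete field $E_\Omega$,
we have $q'(c)\in\cU$. The sections $q'(c)\Phi_i(\theta)$ lie in
$N_2\otimes E_\Omega$ and tend to $q'(c)$. Hence they lie in $\cU$ for
$\theta$ close to $\theta^0$. By Lemma~\ref{lem.approx}, we may assume that
some such $\theta$ lies in $F$. We fix this $\theta$ and define
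\[ z:=[\eps_\theta]\in Z(k(P)) \, . \]
By Step 1, $\lambda=f(z)/f([\eps])$ is defined. Its conjugate $\lambda_0$ is
given by~\eqref{e.error}.

The pairs $(s_1,s_2)\in(N_2\otimes EF)^2$ with $s_1=\lambda s_2$ form
a $k$-vector space. Its base change to $\Omega$ has, as a direct factor,
the space of pairs $(s_1,s_2)\in(N_2\otimes E_\Omega)^2$ with
$s_1=\lambda_0s_2$. We have just seen that this factor meets $\cU\times\cU$.
Applying Lemma~\ref{lem.approx} again, we may assume that
\[ \lambda=s_1/s_2 \, , \]
where $s_1,s_2\in N_2\otimes EF$ have their images under the embedding $0$
in $\cU$.

The remaining places impose no condition. Indeed, over $\Omega'$ the form
$q''$ is isometric to $X_1X_1'+\dots+X_{3w}X_{3w}'$. Substituting the
generating tuple $c$ for $(X_1,\dots,X_{3w})$, we see that
$q''_{E\otimes\Omega'}$ is surjective. By~\eqref{e.places}, we conclude that
\begin{equation} \label{e.interior}
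\text{$s_1$ and $s_2$ are interior points of the image of
$q''_{EF\otimes\Omega}$.}
\end{equation}

\smallskip
\emph{Step 4: representation over $k$.}
Since a generating tuple exists over $\Omega$, the space $N_2$ is spanned by
products of elements of $N_1$. By polarization, $N_2\otimes EF$ has a $k$-basis
of the form $\sigma_1^2,\dots,\sigma_l^2$, with $\sigma_i\in N_1\otimes EF$.
The formula
\[ s_1-q''(c')=\gamma_1(c')\,\sigma_1^2+\dots+\gamma_l(c')\,\sigma_l^2 \]
defines a polynomial map $(\gamma_1,\dots,\gamma_l)$ from the $k$-vector space
$(N_1\otimes EF)^{6w}$ to $k^l$. By~\eqref{e.interior}, the image of the induced
map on $\Omega$-points contains a neighborhood of $0$ in $\Omega^l$.

Choose distinct variables $x_{i_1},\dots,x_{i_l}$ which do not occur
in~\eqref{e.variables}. The subset
$x_{i_1}\Omega^{*2}\times\dots\times x_{i_l}\Omega^{*2}$ of $\Omega^l$ is open,
and $0$ lies in its closure. Its preimage is therefore open and non-empty.
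By Lemma~\ref{lem.approx}, we may assume that this preimage contains
a $k$-point $c'$. Set $q_1:=\langle\gamma_1(c'),\dots,\gamma_l(c')\rangle$.
This is a form over $k$, and
\[ s_1=q''(c')+q_1(\sigma_1,\dots,\sigma_l) \, . \]
Repeating this with $s_2$ and $l$ further variables, we obtain a form $q_2$.
The form $q:=q''\perp q_1\perp q_2$ has dimension $6w+2l$ and satisfies (a).
After we trivialize $\cL$ at the generic point of $P$, both $s_1$ and $s_2$
become non-zero values of $q$ over $EF(P)$. This proves (b).
\end{proof}

\section{Computation of canonical dimension}
\label{sect.main}

\begin{thm} \label{thm.main}
Let $k_0$ be a field of characteristic different from $2$. Let $Z$ be a product
of Weil transfers of generalized Severi-Brauer varieties over $k_0$, as
in~\eqref{e.Z}, and assume that $Z$ has a closed point of odd degree.
Then for every sufficiently large integer $r$ there exist a finitely generated
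purely transcendental extension $k/k_0$ and a tensor product $D$ of $r$
quaternion algebras over $k$ such that

\smallskip
(a) $D\otimes_{k_0}k_0^{\sep}$ is a division algebra, and

\smallskip
(b) $\cd(\SB(D)\times Z_k)=\dim\SB(D)=2^r-1$.
\end{thm}

\begin{proof}
Multiplying $Z$ by a projective space does not change the class of fields over
which it has a point. So we may assume that $\dim Z=e=2^\nu$.
We use the notation of Section~\ref{sect.averaging}, and take $k$, $z$ and $q$
from Proposition~\ref{prop.key}.

Suppose $r\geqslant\nu+2+\frac12\dim q$. By Lemma~\ref{lem.approx}, after
enlarging $k$ we can form a tensor product $C'$ of
$r-\nu-1-\frac12\dim q\geqslant1$ quaternion algebras whose slots, together
with the elements listed in Proposition~\ref{prop.key}(a), are independent.
Let $C(q)$ be the Clifford algebra of $q$, and set
\[ C:=C(q)\otimes C' \qquad\text{and}\qquad
D:=(a_1,b_1)\otimes\dots\otimes(a_\nu,b_\nu)\otimes(a,b)\otimes C \, . \]
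Since $\dim q$ is even, $C(q)$ is a tensor product of $\frac12\dim q$
quaternion algebras. So $D$ is a tensor product of $r$ quaternion algebras.
By Lemma~\ref{lem.division}, $D_\Omega$ is a division algebra. The field
$k\otimes_{k_0}k_0^{\sep}$ embeds in $\Omega$, so (a) follows.
Moreover, $Z(\Omega)\neq\emptyset$, and~\eqref{e.karpenko} gives
\[ \cd(\SB(D)\times Z_k)\geqslant\cd\SB(D_\Omega)=2^r-1 \, . \]

We now prove the opposite inequality. The algebra $C(q)$ has an involution of
the first kind which fixes the underlying space of $q$ pointwise. Choose
an involution of the same type on $C'$. The tensor product of the two is
an orthogonal involution on $C$ satisfying~\eqref{e.clifford}.
Thus Section~\ref{sect.similarity} applies to
\[ Y:=R_{L/k}\SB(C_L\otimes_LH^{\op}) \, . \]
The algebra $C_L\otimes_LH^{\op}$ has degree $2^r/e$ and is Brauer-equivalent
to $D_L$. In particular, $\dim Y=2^r-e$. By Lemma~\ref{lem.transfer}, and
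because $Z$ and $Z^*$ have points over the same fields, it suffices to show that
\begin{equation} \label{e.goal}
\cd(Y\times Z^*)\leqslant\dim Y \, .
\end{equation}

Let $K:=k(Y\times Z^*)$, and let $y\in Y^\circ(K)$ be the generic point of $Y$.
By Lemma~\ref{lem.fibers}, the map $\mu\times\mathrm{id}$ embeds $k(P)$ in $K$.
Thus we may view $z$ as a point of $Z(K)$. Set $\beta:=f([\eps])\in(EFK)^*$.
By Lemma~\ref{lem.position}(b), $\beta$ represents $\pi(\mu(y)\cdot g)$.
By Proposition~\ref{prop.key}(b), $f(z)=\lambda\beta$, where $\lambda$ is
a quotient of two non-zero values of $q$. Let $\tau\in T(K)$ be the class of
$\Nm_{EFK/EK}(f(z))$. Proposition~\ref{prop.lift} now produces a point
$y'\in Y^\circ(K)$ such that
\[ \phi(y')=\tau \, . \]

The point $z$ is defined over a subfield $K_1\subset K$ with
$\trdeg_kK_1\leqslant\dim Z=e$. Since $f$ is defined over $F$, the point $\tau$
is also defined over $K_1$. Hence $y'$ is a $K$-point of the $K_1$-scheme
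$\phi^{-1}(\tau)$, which has dimension at most $\dim Y-e$ by
Lemma~\ref{lem.fibers}. So $y'$ is defined over an intermediate field
$K_1\subset K_2\subset K$ with
\[ \trdeg_kK_2\leqslant e+(\dim Y-e)=\dim Y \, . \]
Both $Y$ and $Z$ have $K_2$-points, and hence so does $Y\times Z^*$.
As $K$ is the function field of $Y\times Z^*$, this proves~\eqref{e.goal}
and the theorem.
\end{proof}

\section{Consequences for division algebras and characters}
\label{sect.consequences}

\begin{cor} \label{cor.ckm}
Let $B$ be a central division algebra of odd degree $d$ over a field $k_0$ of
characteristic different from $2$. For every sufficiently large $r$ there exist
a field $k$ of rational functions over $k_0$ and a central division $k$-algebra
$A$ of degree $2^rd$, with odd part $B_k$, such that
\[ \cd\SB(A)=2^r-1 \, . \]
In particular, if $d>1$, then the upper bound in~\eqref{e.bounds} is
not attained.
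\end{cor}

\begin{proof}
Apply Theorem~\ref{thm.main} to $Z=\SB(B)$, and set $A:=D\otimes_kB_k$.
The two factors are division algebras of coprime degrees. Hence $A$ is
a division algebra, and a field splits $A$ if and only if it splits both
factors. Thus $\cd\SB(A)=\cd(\SB(D)\times Z_k)=2^r-1$.
\end{proof}

Division algebras of every degree exist over $\bbQ$, over $\bbC(x_1,x_2)$, and
over $\mathbb{F}_p(x_1)$. So, for every odd $d>1$, we obtain counterexamples
over fields of rational functions over $\bbQ$, over $\bbC$, and over
$\mathbb{F}_p$ for $p$ odd.

These algebras appear to be very special. Nevertheless, any algebra of the same
degree can be turned into one of them by extending scalars.

\begin{cor} \label{cor.every}
Fix an odd integer $d\geqslant1$ and a characteristic different from $2$.
There exists an integer $r_0$ with the following property. Let $l$ be any field
of this characteristic, and let $A_0$ be any central division $l$-algebra of
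degree $2^rd$, where $r\geqslant r_0$. Then there is a finitely generated field
extension $l'/l$ such that $A_0\otimes_ll'$ is a division algebra and
\[ \cd\SB(A_0\otimes_ll')=2^r-1 \, . \]
\end{cor}

\begin{proof}
Let $\Pi$ be the prime field, $B$ be the generic division algebra of degree $d$
over $\Pi$, and $k_0$ be its center. We use two standard properties of $B$.
First, it remains a division algebra under any extension of the field of
constants $\Pi$. Second, it is split by a field $\widetilde{k}_0\supset k_0$
which is purely transcendental over $\Pi$, namely the field generated by
the entries of the generic matrices.

Choose $r_0$ so that Theorem~\ref{thm.main} applies to $\SB(B)$ for all
$r\geqslant r_0$. Let $k$ and $A=D\otimes B_k$ be as in the proof of
Corollary~\ref{cor.ckm}, and set $n:=2^rd$. For a field $l_1/\Pi$, write
$l_1\cdot k$ for the fraction field of the domain $l_1\otimes_\Pi k$.
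Let $l'$ be the function field of $\SB(A\otimes A_0^{\op})$ over $l\cdot k$.
Then $A$ and $A_0$ become isomorphic over $l'$. The index reduction formula of
Schofield and Van den Bergh~\cite[Theorem 1.3]{sv} states that their common
index over $l'$ is the minimum of the indices of the classes
\[ \xi_i:=(i+1)[A]-i[A_0], \qquad i\in\bbZ, \]
over $l\cdot k$. We claim that $n_p$ divides $\ind\xi_i$ for every $i$ and every
prime $p$.

Suppose $p$ does not divide $i+1$, and let $\bar l$ be an algebraic closure of
$l$. By Theorem~\ref{thm.main}(a), $D\otimes_\Pi\overline{\Pi}$ is a division
algebra. A domain over an algebraically closed field remains a domain after any
extension of this field, so $D$ is a division algebra over $\bar l\cdot k$.
The same is true of $B$, and hence of $A$. Over this field $\xi_i=(i+1)[A]$,
and the claim follows.

Now suppose $p$ divides $i+1$. Since $2[D]=0$, the $p$-primary part of
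$(i+1)[D]$ is trivial. The field
$\widetilde{k}:=\operatorname{Frac}(k\otimes_{k_0}\widetilde{k}_0)$ splits $B$
and is purely transcendental over $\Pi$. So, over the purely transcendental
extension $l\cdot\widetilde{k}$ of $l$, the classes $\xi_i$ and $-i[A_0]$ have
the same $p$-primary part. As $p$ does not divide $i$, the claim follows again.

We conclude that $A_0\otimes_ll'\simeq A\otimes_kl'$ is a division algebra.
The canonical dimension of its Severi-Brauer variety is at most
$\cd\SB(A)=2^r-1$, and it is at least $2^r-1$ by~\eqref{e.bounds}.
\end{proof}

We now turn to characters. Let $k$ be a field of characteristic $0$, and let
$\chi$ be an absolutely irreducible $k$-valued character of a finite group.
The corresponding simple factor of the group algebra is a matrix algebra over
a central division $k$-algebra $A_\chi$, whose degree is the Schur index
$m_k(\chi)$. The character $\chi$ is afforded by a representation over a field
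$K/k$ exactly when $K$ splits $A_\chi$. Thus the invariants introduced
in~\cite[\S8]{kr} are
\[ \ed(\chi)=\cd\SB(A_\chi) \qquad\text{and}\qquad
\ed_p(\chi)=m_k(\chi)_p-1 \, . \]

\begin{cor} \label{cor.characters}
For every odd integer $d>1$ and every sufficiently large $r$, there exist
a finitely generated field $k$ of characteristic $0$, a finite group, and
an absolutely irreducible $k$-valued character $\chi$ of this group such that
\[ m_k(\chi)=2^rd \qquad\text{and}\qquad
\ed(\chi)=\ed_2(\chi)=2^r-1<\sum_p\ed_p(\chi) \, . \]
\end{cor}

\begin{proof}
By a theorem of Brauer~\cite{brauer} (see also~\cite[\S10]{kr}), every positive
integer is the Schur index of some absolutely irreducible character over some
number field. Choose such a character $\chi$ and number field $l$ for the
integer $2^rd$. Adjoining the values of $\chi$ to $l$ does not change the Schur
index, so we may assume that $\chi$ is $l$-valued. Now apply
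Corollary~\ref{cor.every} to $A_0=A_\chi$, and take $k:=l'$.
\end{proof}

\begin{remark}
The integer $r$ produced by our proof is very large, and we have not tried to
estimate it. By~\cite{ckm}, there is no counterexample of degree $6$ in
characteristic $0$.
\end{remark}

\begin{remark}
In all of our examples the $2$-primary component of the algebra has exponent $2$
and large index. The method therefore says nothing about algebras of odd degree,
or about algebras whose exponent equals their index. The latter include algebras
over number fields, and also generic division algebras, which govern the
canonical dimension of $\PGL_n$. In particular, we do not contradict the formulas
obtained conditionally in~\cite{bdh} and~\cite{scavia}.
Corollary~\ref{cor.every} does show that a proof of the conjectured formula for
all generic algebras would have to use more than the fact that they are
division algebras.
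\end{remark}

\end{document}
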